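\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}

\title[ODE blow-up at almost every non-characteristic point]{ODE blow-up at almost every non-characteristic point for the focusing energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider arbitrary blow-up solutions of the focusing energy-critical wave equation in dimensions $3$, $4$ and $5$, with no symmetry and no bound on the energy norm. We prove that at almost every non-characteristic point of the blow-up surface the solution converges, in the energy norm, to an explicit Lorentz transform of the ODE solution. If the data have one more derivative, the points where this happens form an open set, on which the blow-up surface is $C^{1,\alpha}$. The convergence also holds for all subcritical powers, and in a weaker form for every power and every dimension. The proof replaces the self-similar Lyapunov functional, which is not available above the conformal exponent, by a square function estimate near a Lipschitz graph.
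\end{abstract}

\maketitle

\section{Introduction}

We study the focusing wave equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=|u|^{p-1}u,\qquad x\in\R^d .
\end{equation}
Our main interest is the energy-critical case $p=p_S:=\frac{d+2}{d-2}$, $3\le d\le5$. Subcritical powers require no extra work. So, unless otherwise stated, $2\le d\le 5$ and $1<p\le p_S$, where any finite $p$ is allowed if $d=2$.

Data $(u_0,u_1)\in H^1_{\loc}\times L^2_{\loc}$ determine a unique maximal solution. Locally, $\vec u=(u,\partial_tu)$ is continuous with values in $H^1\times L^2$, and $u\in L^p_tL^{2p}_x$. The domain of $u$ is the union of the backward light cones in which such a solution exists. If $u$ is not global, this domain is
\[
D=\{(t,x):\ 0\le t<T(x)\},
\]
where $T$ is $1$-Lipschitz. The graph of $T$ is the \emph{blow-up surface}. A point $x_0$ is \emph{non-characteristic} if, for some $\delta<1$, one has $T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$. At a point of differentiability this means that $|\nabla T(x_0)|<1$.

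Set
\[
a=\frac2{p-1},\qquad \kappa=\big(a(a+1)\big)^{a/2}.
\]
The equation is invariant under $u\mapsto\lambda^au(\lambda t,\lambda x)$ and under Lorentz transformations. The ODE solution $\kappa(t_0-t)^{-a}$ therefore generates the family
\begin{equation}\label{ODE}
U_{t_0,x_0,\ell}(t,x)=\frac{\kappa\,(1-|\ell|^2)^{a/2}}{\big(t_0-t+\ell\cdot(x-x_0)\big)^{a}},\qquad |\ell|<1 .
\end{equation}

We now review what is known about blow-up in the energy-critical case. Solutions that stay bounded in $\dot H^1\times L^2$ up to the first blow-up time are said to be of type II, and the others of type I. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} proved that bounded solutions decompose, along a sequence of times, into solitons and a regular part. In the radial case the decomposition holds for all times \cite{DKM,JL}. For bounded global solutions in dimension $3$, Chen, Holmer and Shen obtained it along a subsequence of any sequence of times \cite{CHS2}. They also showed that the profiles need not be fixed \cite{CHS1}.

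For type I solutions, the expectation stated in the introduction of \cite{DJKM} is that the building blocks are the functions \eqref{ODE}. Evidence for this comes from two directions.

The first is the theory of conformal and subconformal powers, $p\le p_c:=1+\frac4{d-1}$. It rests on the Lyapunov functional of Antonini and Merle \cite{AM}. Merle and Zaag used it to obtain the blow-up rate at non-characteristic points \cite{MZrate}. In dimension one they proved convergence to \eqref{ODE} at every such point, and the $C^1$ regularity of $T$ there \cite{MZ1,MZ2}. In higher dimensions their nonradial results on profiles assume that the solution is already close to \eqref{ODE} \cite{MZ3}; see also the survey \cite{Zaag}. For $p>p_c$, and in particular for $p=p_S$, the functional is no longer defined. The general upper bounds of Killip, Stovall and Vi\c san \cite{KSV} and of Hamza and Zaag \cite{HZ1,HZ2}, valid for $p_c<p<p_S$, exceed the size of \eqref{ODE} by a power of the distance to the singularity. Kaabi \cite{Kaabi} obtains the ODE rate under an assumption on the profile.

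The second direction concerns special solutions. Caffarelli and Friedman \cite{CF} treated $d\le3$ under sign and monotonicity conditions on the data. The stability of \eqref{ODE} has been proved in several settings, among others by Donninger and Sch\"orkhuber \cite{DS}, Donninger \cite{Don}, Ostermann \cite{Ost}, and Kadar and Li \cite{KL}.

None of these results says that a general nonradial solution of the energy-critical equation ever comes close to \eqref{ODE}. We prove that it does so at almost every non-characteristic point. Write $\partial=\nabla_{t,x}$.

\begin{theorem}\label{th:main}
Let $u$ be a maximal solution of \eqref{NLW}, with data in $H^1_{\loc}\times L^2_{\loc}$, which is not global. For almost every non-characteristic point $x_0$ there is a sign $\iota\in\{\pm1\}$ with the following property. Let $\ell=\nabla T(x_0)$, $U=U_{T(x_0),x_0,\ell}$ and $\tau=T(x_0)-t$. For every $K>1$ such that $K|\ell|<1$,
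\begin{equation}\label{conv}
\tau^{a+1-\frac d2}\Big(\big\|\partial(u-\iota U)(t)\big\|_{L^2(B(x_0,K\tau))}
+\tau^{-1}\big\|(u-\iota U)(t)\big\|_{L^2(B(x_0,K\tau))}\Big)\longrightarrow0
\end{equation}
as $t\uparrow T(x_0)$.
\end{theorem}

If $p=p_S$, then $a+1-\frac d2=0$, and \eqref{conv} is convergence in the energy norm. Thus at these points the local energy norm stays bounded, and there are no solitons and no dispersive term. The convergence holds for all times, and not only along a sequence.

We call $x_0$ an \emph{ODE point} if there are $\iota$, $\ell$ and $K>1$, with $K|\ell|<1$, such that $\{t\}\times B(x_0,K\tau)\subset D$ for small $\tau$ and \eqref{conv} holds. For smoother data, Theorem \ref{th:main} leads to a partial regularity theorem for the blow-up surface.

\begin{theorem}\label{th:reg}
Assume in addition that $p\ge2$, which is the case if $p=p_S$, and that the data belong to $H^2_{\loc}\times H^1_{\loc}$. Then the set $\mathcal O$ of ODE points is open, and it contains almost every non-characteristic point. For every $\alpha<1$ we have $T\in C^{1,\alpha}_{\loc}(\mathcal O)$, and $|\nabla T|<1$ on $\mathcal O$. At each point of $\mathcal O$, the quantity in \eqref{conv} is $O(\tau^\alpha)$ for some $K>1$.
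\end{theorem}

In particular, $|\nabla T|=1$ almost everywhere outside $\mathcal O$.

The core of the paper is a statement about boundary limits which uses no Cauchy theory, and which holds for all powers, including supercritical ones. Given $x_0$, we rescale and reverse time:
\begin{equation}\label{resc}
u_\lambda(t,x)=\lambda^au\big(T(x_0)-\lambda t,\ x_0+\lambda x\big),\qquad
U_\ell=\kappa z_\ell^{-a},\qquad z_\ell=\frac{t+\ell\cdot x}{\sqrt{1-|\ell|^2}} .
\end{equation}
\emph{Admissible} solutions are defined in Section \ref{s:prel}. They include all $C^2$ solutions and the solutions of Theorem \ref{th:main}.

\begin{theorem}\label{th:fatou}
Let $d\ge1$ and $p>1$ be arbitrary. Let $T>0$ be continuous on an open set $O\subset\R^d$, and let $u$ be an admissible solution of \eqref{NLW} in $\{x\in O,\ 0<t<T(x)\}$. Let $E$ be the set where $T$ is differentiable and $|\nabla T|<1$. For almost every $x_0\in E$ there is $\iota\in\{-1,0,1\}$ such that, with $\ell=\nabla T(x_0)$,
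\[
u_\lambda\longrightarrow\iota\, U_\ell\quad\text{in }\ H^1_{\loc}\cap L^{p+1}_{\loc}\big(\{t+\ell\cdot x>0\}\big),\qquad\text{as }\lambda\to0 .
\]
\end{theorem}

\begin{remark}
The exceptional set in Theorem \ref{th:main} cannot be removed. The singular points of a type II solution are minima of $T$, hence non-characteristic, and their profiles are solitons. In Appendix \ref{app} we give smooth data, for $p=p_S$ and $d=3,4$, whose exceptional set contains a ball of dimension $d-2$.
\end{remark}

\begin{remark}
These results are not a complete description of type I blow-up. They do not identify the profile at a prescribed point, such as a minimum of $T$, and they say nothing about the set where $|\nabla T|=1$. We also do not prove that every type I solution has a set of non-characteristic points of positive measure.
\end{remark}

Let us describe the proof. Instead of working in the light cone of one point, we treat a positive measure set of points at once. On such a set $\nabla T$ is almost constant. After a Lorentz transformation and a time reversal, the solution is then defined above a graph with small Lipschitz constant. Let $z$ be a regularized Lorentzian distance to this graph, and let $w=z^au$. Then $w$ solves a damped wave equation, with errors that measure the curvature of the level sets of $z$. Its energy is almost monotone for every $p$. The reason is that the cut-off does not shrink to a point, and it is this shrinking that produces the restriction $p\le p_c$.

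Two difficulties remain. First, the energy has no sign. We deal with this by adding to the energy identity the multiplier of Levine's concavity argument \cite{Lev}, and by using the test function method of Mitidieri and Pohozaev \cite{MP}. The resulting flux is coercive through surfaces of small slope, though not through light cones. Second, the curvature errors carry a factor $w^2$, on which we have no pointwise bound. We absorb them with a multiplier supported where $|w|$ is large. This gives
\[
\iint z\,|\partial w|^2\,dx\,dt<\infty ,
\]
and it follows that $w$ has a nontangential limit in $\{0,\pm\kappa\}$ almost everywhere. For $p\le p_S$, the small data theory excludes the limit $0$.

The use of sawtooth domains and area integrals goes back to the local Fatou theorems of Calder\'on and Stein for harmonic functions \cite{Stein}. The regularized distance is the one of Dahlberg, Kenig and Stein (see \cite{Dahl}), and the square integrability of its curvature is an elementary form of Dorronsoro's theorem \cite{Dor}. The passage from Theorem \ref{th:main} to Theorem \ref{th:reg} is a stability argument, close in spirit to \cite{MZ3,Ost,KL}. We give a direct proof, by a Campanato iteration, at the regularity that we need.

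The paper is organized as follows.
\begin{itemize}
\item Section \ref{s:prel} recalls the local Cauchy theory and the conservation laws.
\item Section \ref{s:layer} bounds the solution on layers parallel to a Lipschitz graph.
\item Section \ref{s:sq} contains the square function estimate.
\item Section \ref{s:ae} proves Theorems \ref{th:fatou} and \ref{th:main}.
\item Section \ref{s:reg} proves Theorem \ref{th:reg}.
\end{itemize}

\section{Preliminaries on the Cauchy problem and the conservation laws}\label{s:prel}

We write
\[
F(u)=|u|^{p-1}u,\qquad \Box=\partial_t^2-\Delta,\qquad Q(f,g)=f_tg_t-\nabla f\cdot\nabla g .
\]
In the variables \eqref{resc} the equation is solved towards decreasing $t$, and \eqref{conv} reads
\[
\vec u_\lambda(1)\to\iota\vec U_\ell(1)\quad\text{in }H^1\times L^2(B_K).
\]

\subsection{Perturbation theory}
A \emph{shrinking region} is a set $\Rg=\{t_1<t\le t_2,\ |x|<R(t)\}$, where $R$ is Lipschitz and $R'\ge1$. Let $S=L^p_tL^{2p}_x(\Rg)$ and
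\[
\|v\|_{X^1}=\sup_t\|\vec v(t)\|_{H^1\times L^2(B_{R(t)})}+\|v\|_S,\qquad
\|v\|_{X^2}=\|v\|_{X^1}+\|\nabla v\|_{X^1}.
\]
The Strichartz estimates \cite{GV} (the Sobolev inequality if $d=2$) and finite speed of propagation give
\begin{equation}\label{str}
\|v\|_{X^1}\le C_{\Rg}\big(\|\vec v(t_2)\|_{H^1\times L^2(B_{R(t_2)})}+\|\Box v\|_{L^1_tL^2_x(\Rg)}\big).
\end{equation}
By H\"older's inequality,
\begin{equation}\label{hold}
\big\||f|^{p-1}g\big\|_{L^1_tL^2_x}\le\|f\|_S^{p-1}\|g\|_S .
\end{equation}
Applied to difference quotients, \eqref{str} and \eqref{hold} show that $H^2\times H^1$ regularity persists as long as the $S$ norm is finite.

\begin{lemma}\label{lm:pert}
Let $U$ be a solution of \eqref{NLW} which is smooth on $\overline\Rg$; $U=0$ is allowed. There are $\eps_0,C>0$ with the following properties. Let $u$ be a maximal solution, solved towards decreasing $t$ and defined on the top of $\Rg$, and let $v=u-U$.
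\begin{enumerate}
\item[(a)] If $\eps=\|\vec v(t_2)\|_{H^1\times L^2}\le\eps_0$, then $u$ is defined on $\Rg$ and $\|v\|_{X^1}\le C\eps$.
\item[(b)] Assume that $p\ge2$, that $U>0$ on $\overline\Rg$, and that $\eps=\|\vec v(t_2)\|_{H^2\times H^1}\le\eps_0$. Let $v^L$ solve $\Box v^L=F'(U)v^L$ with the same data as $v$. Then $\|v\|_{X^2}\le C\eps$ and $\|v-v^L\|_{X^2}\le C\eps^2$.
\end{enumerate}
The constants are uniform for $U$ in a compact family.
\end{lemma}

\begin{proof}
Part (a) is the usual long time perturbation lemma (see \cite[Lemma 2.6]{DJKM}). It follows from \eqref{str} and \eqref{hold} after splitting $(t_1,t_2]$ into intervals on which $\|U\|_S$ is small.

For (b), let $N=F(U+v)-F(U)-F'(U)v$. Treating separately the cases $|v|\le\frac12\min U$ and $|v|>\frac12\min U$, we find
\[
|N|+|\nabla N|\lesssim v^2+|v|^p+\big(|v|+|v|^{p-1}\big)|\nabla v| .
\]
Since $p\ge2$, we have $S\subset L^2_tL^4_x$. Hence $\|N\|_{L^1_tH^1_x}\lesssim\|v\|_{X^2}^2+\|v\|_{X^2}^p$. By Gronwall's lemma, \eqref{str} and its differentiated version also hold for the operator $\Box-F'(U)$. A continuity argument gives both bounds.
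\end{proof}

\subsection{Admissible solutions}
Let $d\ge1$ and $p>1$, and let $\Omega\subset\R^{1+d}$ be open. A function $u\in H^1_{\loc}\cap L^{p+1}_{\loc}(\Omega)$ is an \emph{admissible solution} if $\Box u=F(u)$ in the sense of distributions, and if energy and momentum are locally conserved:
\begin{equation}\label{em}
\iint Q(\varphi,u)\,Yu-(Y\varphi)\Big(\frac12Q(u,u)+\frac{|u|^{p+1}}{p+1}\Big)=0
\end{equation}
for all $\varphi\in C_c^\infty(\Omega)$ and all constant vector fields $Y$.

This class is invariant under scaling, Lorentz transformations and time reversal. It contains the solutions of Theorem \ref{th:main}. Indeed, for these solutions $F(u)\in L^1_tL^2_x$ locally, and \eqref{em} follows by mollifying in $x$.

The equation may be tested against any compactly supported function in $H^1\cap L^{p+1}$. Testing against $\psi u$, with $\psi\in C_c^\infty(\Omega)$, gives
\begin{equation}\label{vir}
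\iint\psi\big(Q(u,u)+|u|^{p+1}\big)=\frac12\iint u^2\,\Box\psi .
\end{equation}

\section{Control of the solution near a Lipschitz graph}\label{s:layer}

In this section and the next, $d\ge1$ and $p>1$ are arbitrary, and we make the following assumption.

\medskip
\noindent\textbf{(H)} \emph{The function $h:\R^d\to\R$ is $\eta$-Lipschitz and tends to $+\infty$ at infinity. The function $u$ is an admissible solution in $\Omega=\{h(x)<t<t_2\}$. For some $t_1<t_2$,}
\[
\iint_{\Omega\cap\{t>t_1\}}|\partial u|^2+|u|^{p+1}<\infty .
\]

The set $\Omega$ is bounded. We take $\eta\le\eta_0$, where $\eta_0=\eta_0(d,p)$ is small. Constants denoted by $C$ or $c$ depend only on $d$ and $p$. Constants denoted by $C_u$ may also depend on $u$, $h$, $t_1$ and $t_2$.

\subsection{The regularized distance}
Let $\varrho\in C_c^\infty(B_1)$ be even and nonnegative, with integral $1$. Let $h_s=h*\varrho_s$, where $\varrho_s=s^{-d}\varrho(\cdot/s)$. Then $|\partial_sh_s|\le\eta$ and $|\nabla h_s|\le\eta$. So the equation
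\[
t=\rho+h_\rho(x)
\]
defines a smooth function $\rho(t,x)>0$ on $\{t>h(x)\}$. It is comparable to $t-h(x)$, and it satisfies $|\rho_t-1|\le C\eta$ and $|\nabla\rho|\le\eta\rho_t$. Set
\[
\beta(t,x)=\sum_{j=2}^3s^{j-1}\big|\nabla_{s,x}^jh_s(x)\big|\Big|_{s=\rho(t,x)},\qquad z=\frac{\rho}{\sqrt{Q(\rho,\rho)}} .
\]

\begin{lemma}\label{lm:dist}
We have $\beta\le C\eta$, $z\approx\rho$, $|z_t-1|+|\nabla z|\le C\eta$, and
\begin{equation}\label{zb}
\rho|\partial^2\rho|+\rho^2|\partial^3\rho|+|Q(z,z)-1|+z|\partial^2z|\le C\beta,\qquad
\iint_\Omega\frac{\beta^2}{z}<\infty .
\end{equation}
If $h$ is differentiable at $x_0$ with gradient $\mu$, then, as $\lambda\to0$,
\begin{equation}\label{ztan}
\lambda^{-1}z\big(h(x_0)+\lambda t,\ x_0+\lambda x\big)\longrightarrow\frac{t-\mu\cdot x}{\sqrt{1-|\mu|^2}}\quad\text{in }C^1_{\loc}(\{t>\mu\cdot x\}).
\end{equation}
\end{lemma}

\begin{proof}
Each first derivative of $h_s$ in $(s,x)$ is a sum of terms $\partial_ih*\Phi_s$, with $\Phi\in C_c^\infty$. Applying $s\partial_s$ or $s\partial_k$ replaces $\Phi$ by $-\operatorname{div}(y\Phi)$ or by $\partial_k\Phi$, and both have mean zero. Hence the derivatives that appear in $\beta$ are sums of terms $\partial_ih*\Psi_s$ with $\int\Psi=0$. This gives $\beta\le C\eta$.

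By Plancherel's theorem,
\[
\int_0^\infty\|g*\Psi_s\|_{L^2}^2\,\frac{ds}s\lesssim\|g\|_{L^2}^2 .
\]
Take for $g$ the restriction of $\partial_ih$ to a large ball, and change variables from $t$ to $s=\rho$. This gives the integral bound in \eqref{zb}.

The bounds on $\partial^2\rho$ and $\partial^3\rho$ follow by implicit differentiation. They imply that $\partial z=Q(\rho,\rho)^{-1/2}\partial\rho+O(\beta)$ and $\partial^2z=O(\beta/\rho)$, and the other pointwise bounds follow.

Finally, the construction commutes with dilations, and the rescalings of $h$ at $x_0$ converge locally uniformly to $\mu\cdot x$. So the rescalings of $\rho$ converge to $t-\mu\cdot x$ in $C^\infty_{\loc}$. This gives \eqref{ztan}.
\end{proof}

\subsection{The estimate on layers}
From now on we let
\[
w=z^au .
\]
Fix an integer $m\ge 2a+2$. Let $\zeta\ge0$ be smooth, supported in $[1,2]$ and positive on $(1,2)$, with $\int\zeta^m=1$. Let $\Theta(s)=\int_{-\infty}^s\zeta^m$. Let $\chi(t)\in[0,1]$ be smooth, equal to $1$ for $t\le t_1$ and to $0$ for $t\ge\frac12(t_1+t_2)$. For $0<\eps<1$, set
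\begin{equation}\label{phi}
\varphi=\Theta(\rho/\eps)\,\chi(t)\in C_c^\infty(\Omega).
\end{equation}

\begin{prop}\label{pr:layer}
For all $0<\eps<1$,
\begin{equation}\label{layer}
\frac1\eps\iint_{\Omega\cap\{\eps\le\rho\le2\eps\}}z^2|\partial w|^2+w^2+|w|^{p+1}\le C_u .
\end{equation}
\end{prop}

\begin{proof}
Fix $\gamma\in(\frac1{p+1},\frac12)$. Take \eqref{em} with $Y=\partial_t$, and add $\gamma$ times \eqref{vir} with $\psi=\varphi_t$. We obtain
\begin{multline}\label{flux}
\iint\varphi_t\Big[\Big(\frac12+\gamma\Big)u_t^2+\Big(\frac12-\gamma\Big)|\nabla u|^2+\Big(\gamma-\frac1{p+1}\Big)|u|^{p+1}\Big]\\
-\iint u_t\,\nabla\varphi\cdot\nabla u=\frac\gamma2\iint u^2\,\Box\varphi_t .
\end{multline}
The terms in which $\chi$ is differentiated are supported in $\{t>t_1\}$, and they contain at most two derivatives of $\Theta(\rho/\eps)$. By (H) they are at most $C_u\eps^{-2}$.

In the other terms on the left, $\partial\varphi$ is replaced by $\eps^{-1}\chi\zeta^m\partial\rho$, where $\zeta=\zeta(\rho/\eps)$. Since $|\nabla\rho|\le\eta\rho_t$ and $\eta$ is small, the cross term is absorbed by the squares. By \eqref{zb}, the remaining part of $\Box\varphi_t$ is at most $C\eps^{-3}\chi\zeta^{m-2}$. Therefore
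\[
\frac c\eps\iint\chi\zeta^m\big(|\partial u|^2+|u|^{p+1}\big)\le\frac C{\eps}\iint\chi\,\eps^{-2}\zeta^{m-2}u^2+C_u\eps^{-2}.
\]
We have $2\frac{p+1}{p-1}=2a+2\le m$, and hence $m-2\ge\frac{2m}{p+1}$. Young's inequality gives, for every $\delta>0$,
\[
\eps^{-2}\zeta^{m-2}u^2\le\delta\,\zeta^m|u|^{p+1}+C_\delta\,\eps^{-2a-2}\mathbf 1_{\{\eps\le\rho\le2\eps\}} .
\]
The set $\Omega\cap\{\eps\le\rho\le2\eps\}$ has measure at most $C_u\eps$. Choosing $\delta$ small, we get
\[
\frac1\eps\iint\chi\zeta^m\big(|\partial u|^2+|u|^{p+1}\big)\le C_u\,\eps^{-2a-2}.
\]
Apply this with finitely many comparable values of $\eps$, and use (H) on $\{t>t_1\}$. The same bound then holds with $\chi\zeta^m$ replaced by the indicator function of $\Omega\cap\{\eps\le\rho\le2\eps\}$.

It remains to note that $|w|^{p+1}=z^{2a+2}|u|^{p+1}$, that $w^2\le1+|w|^{p+1}$, and that $z\partial w=z^{a+1}\partial u+aw\,\partial z$.
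\end{proof}

\section{The square function estimate}\label{s:sq}

Let
\[
V(w)=\frac{a(a+1)}2w^2-\frac{|w|^{p+1}}{p+1} .
\]
The zeros of $V'$ are $0$ and $\pm\kappa$. Substituting $u=z^{-a}w$ in \eqref{NLW}, and using $ap=a+2$, we find
\begin{equation}\label{weq}
z^2\Box w-2az\,Q(z,w)+V'(w)=e\,w,\qquad e=a(a+1)\big(1-Q(z,z)\big)+az\Box z .
\end{equation}
By Lemma \ref{lm:dist}, $|e|\le C\beta\le 1$.

\begin{prop}\label{pr:sq}
Assume \emph{(H)} with $\eta\le\eta_0$. There is $M=M(d,p)$ such that
\begin{equation}\label{sq}
\iint_{\Omega\cap\{t<t_1\}}z\,|\partial w|^2+\frac{(|w|-M)_+^{p+1}}z<\infty .
\end{equation}
\end{prop}

\begin{proof}
Let $M\ge1$ and $g(w)=\operatorname{sgn}(w)(|w|-M)_+$. With $\varphi$ as in \eqref{phi}, set
\[
I=\iint\varphi\,z|\partial w|^2,\qquad J=\iint\varphi\,\frac{|g(w)||w|^p}z .
\]
Both are finite, and we shall bound them uniformly in $\eps$. By Proposition \ref{pr:layer} and (H),
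\begin{equation}\label{bdry}
\iint|\partial\varphi|\big(z^2|\partial w|^2+w^2+|w|^{p+1}\big)\le C_u .
\end{equation}

\emph{Step 1: the energy identity.} Multiplying \eqref{weq} by $w_t$ gives
\begin{equation}\label{wen}
\partial_t\Big(\frac{z^2}2|\partial w|^2+V(w)\Big)-\operatorname{div}\big(z^2w_t\nabla w\big)=\mathcal D+e\,ww_t,
\end{equation}
where
\[
\mathcal D=zz_t\big((2a+1)w_t^2+|\nabla w|^2\big)-(2a+2)\,z\,w_t\,\nabla z\cdot\nabla w .
\]
Let us check that \eqref{wen} holds, in the sense of distributions, for admissible solutions. For any smooth function $u$, whether or not it is a solution, the difference of the two sides of \eqref{wen} equals
\[
(\Box u-F(u))\big(z^{2a+2}u_t+az^{2a+1}z_t\,u\big).
\]
So, once tested, this difference is a linear combination of the expressions in \eqref{em} (with $Y=\partial_t$) and \eqref{vir}, for suitable test functions. All these expressions are continuous on $H^1\cap L^{p+1}$. By density the same relation holds for our $u$, for which they vanish.

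If $\eta$ is small, then $\mathcal D\ge cz|\partial w|^2$. Test \eqref{wen} against $\varphi$. Use \eqref{bdry} and the inequality
\[
|eww_t|\le\frac c2\,zw_t^2+C\beta^2\frac{w^2}z .
\]
This gives
\begin{equation}\label{I}
I\le C_u+C\iint\varphi\,\beta^2\frac{w^2}z .
\end{equation}

\emph{Step 2: the large values of $w$.} Testing \eqref{weq} against $\varphi\,g(w)/z$ gives
\begin{multline*}
\iint\frac\varphi z\,g(w)\big(ew-V'(w)\big)=-\iint\varphi z\,g'(w)Q(w,w)\\
-(2a+1)\iint\varphi\,g(w)Q(z,w)-\iint z\,g(w)Q(\varphi,w).
\end{multline*}
If $M^{p-1}\ge2(a(a+1)+1)$, the left side is at least $J/2$. On the right, the first term is at most $I$, and the third is at most $C_u$ by \eqref{bdry}. The second is at most $CI+C\iint\varphi\,g(w)^2/z$. Now
\[
g(w)^2\le M^{1-p}|g(w)||w|^p .
\]
Fixing $M=M(d,p)$ large, we obtain
\begin{equation}\label{J}
J\le CI+C_u .
\end{equation}

\emph{Step 3: conclusion.} We have $w^2\le2M^2+2g(w)^2$ and $\beta\le C\eta$. So \eqref{I}, \eqref{zb} and \eqref{J} give
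\[
I\le C_u+CM^2\iint_\Omega\frac{\beta^2}z+C\eta^2J\le C_u+C\eta^2I .
\]
For $\eta\le\eta_0(d,p)$ we conclude that $I+J\le C_u$. Let $\eps\to0$, and note that $|g(w)|^{p+1}\le|g(w)||w|^p$.
\end{proof}

\section{Convergence to the ODE profile at almost every point}\label{s:ae}

\subsection{Nontangential limits on the graph}

\begin{lemma}\label{lm:nt}
Assume \emph{(H)} with $\eta\le\eta_0$, and let $\Gamma=\{t>2\eta|x|\}$. For almost every $x_0$ such that $h(x_0)<t_1$ there is $\iota\in\{-1,0,1\}$ such that, with $\mu=\nabla h(x_0)$,
\[
\lambda^au\big(h(x_0)+\lambda t,\ x_0+\lambda x\big)\longrightarrow\iota\, U_{-\mu}\quad\text{in }H^1_{\loc}\cap L^{p+1}_{\loc}(\Gamma),\qquad\text{as }\lambda\to0 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma(x_0)=\big((h(x_0),x_0)+\Gamma\big)\cap\{t<t_1\}$. On this set, $z\approx t-h(x)\approx t-h(x_0)$ and $|x-x_0|\le Cz/\eta$. Hence a given point $(t,x)$ belongs to $\Gamma(x_0)$ only for $x_0$ in a set of measure at most $C(z/\eta)^d$. By Proposition \ref{pr:sq} and Fubini's theorem, for almost every $x_0$,
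\begin{equation}\label{area}
\iint_{\Gamma(x_0)}z^{1-d}|\partial w|^2+z^{-1-d}(|w|-M)_+^{p+1}<\infty .
\end{equation}
Fix such a point, at which $h$ is also differentiable. Let $w^\lambda(t,x)=w(h(x_0)+\lambda t,x_0+\lambda x)$. The integral \eqref{area} is scale invariant, and its tails tend to zero. So, as $\lambda\to0$,
\[
\partial w^\lambda\to0\ \text{ in }L^2_{\loc}(\Gamma),\qquad (|w^\lambda|-M)_+\to0\ \text{ in }L^{p+1}_{\loc}(\Gamma).
\]

Let $c(\lambda)$ be the mean of $w^\lambda$ over a fixed ball compactly contained in $\Gamma$. It is continuous in $\lambda$, and it stays bounded as $\lambda\to0$. By Poincar\'e's inequality, $w^\lambda-c(\lambda)\to0$ in $H^1_{\loc}(\Gamma)$. The convergence also holds in $L^{p+1}_{\loc}$, because $w^\lambda$ is the sum of a uniformly bounded function and a function that tends to $0$ in $L^{p+1}_{\loc}$.

Suppose that $c(\lambda_n)\to c_*$ for a sequence $\lambda_n\to0$. By \eqref{ztan}, the corresponding rescalings of $u$ converge to $c_*z_{-\mu}^{-a}$ in $H^1_{\loc}\cap L^{p+1}_{\loc}(\Gamma)$. This limit solves \eqref{NLW}, which means that $V'(c_*)=0$. The set of limit points of $c(\lambda)$ is therefore a connected subset of $\{0,\pm\kappa\}$, that is, a single point.
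\end{proof}

\subsection{Proof of Theorem \ref{th:fatou}}
Let $D=\{x\in O,\ 0<t<T(x)\}$, and fix $\eta\le\eta_0$.

\emph{Step 1: a countable decomposition.} For $\ell_0\in\mathbb Q^d$ with $|\ell_0|<1$, let $\Lambda$ be a time-reversing Lorentz transformation that maps $\{t<\ell_0\cdot x\}$ onto $\{t>0\}$. For rational $r>0$, let
\[
\mathcal C_r=\{\tfrac\eta2|x|\le t\le r\}\setminus\{0\},\qquad
E(\ell_0,r)=\{x\in E:\ \Lambda(T(x),x)+\mathcal C_r\subset\Lambda D\}.
\]
These are Borel sets, and they cover $E$. Indeed, given $x\in E$, choose $\ell_0$ so close to $\nabla T(x)$ that the image of the tangent plane has slope less than $\eta/4$, and then choose $r$ small.

By inner regularity it suffices to consider a compact set $E_0\subset E(\ell_0,r)$ such that
\[
Z=\{\Lambda(T(x),x):\ x\in E_0\}
\]
has diameter less than $r/10$.

\emph{Step 2: the sawtooth domain.} No point of $Z$ lies in $\Lambda D$. Hence $|t-t'|\le\frac\eta2|x-x'|$ for any two points $(t,x)$ and $(t',x')$ of $Z$. Define
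\[
h(x)=\min_{(t',x')\in Z}\big(t'+\eta|x-x'|\big),\qquad t_1=\min h+\frac r4,\qquad t_2=\min h+\frac r2 .
\]
The function $h$ is $\eta$-Lipschitz and tends to $+\infty$. Its graph contains $Z$, and $Z\subset\{t<t_1\}$.

Let $\Omega=\{h(x)<t<t_2\}$. Every point of $\overline\Omega\setminus Z$ lies in $Z+\mathcal C_r\subset\Lambda D$. In particular, $\overline\Omega\cap\{t\ge t_1\}$ is a compact subset of $\Lambda D$. So the admissible solution $u\circ\Lambda^{-1}$ satisfies (H), and Lemma \ref{lm:nt} applies to it.

\emph{Step 3: back to the original frame.} The map that sends $y$ to the space component of $\Lambda^{-1}(h(y),y)$ is Lipschitz, so it preserves null sets. Hence, for almost every $x_0\in E_0$, the conclusion of Lemma \ref{lm:nt} holds at the point $\Lambda(T(x_0),x_0)$.

Near this point, $\{t>h\}\subset\Lambda D$. Two half-spaces through the same point that are contained one in the other coincide. So the tangent plane to the graph of $h$ is the image under $\Lambda$ of the tangent plane to the graph of $T$. The function $z_\ell$ is the Lorentzian distance to the tangent plane, and this distance is preserved by $\Lambda$.

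We have thus proved that $u_\lambda\to\iota U_\ell$ on the cone corresponding to $\Gamma$. Since $|\mu|\le\eta$, this cone contains $\{t>C\eta|x|\}$ in the rest frame of the tangent plane. Finally, let $\eta$ run through a sequence tending to $0$, and discard countably many null sets. The cones exhaust $\{t+\ell\cdot x>0\}$, and $\iota$ is the same for all of them because they overlap. \qed

\subsection{Proof of Theorem \ref{th:main}}
By Rademacher's theorem, almost every non-characteristic point belongs to $E$. Let $x_0$ be a point at which the conclusion of Theorem \ref{th:fatou} holds, and let $K>1$ satisfy $K|\ell|<1$. For small $\lambda$, the function $u_\lambda$ is defined on $\{1\le t\le2,\ |x|\le Kt\}$, and it converges to $\iota U_\ell$ in $H^1$ of this set. Every sequence $\lambda_n\to0$ therefore has a subsequence along which, for some $t_*\in(1,2)$,
\begin{equation}\label{slice}
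\vec u_{\lambda_n}(t_*)\longrightarrow\iota\vec U_\ell(t_*)\quad\text{in }H^1\times L^2(B_{Kt_*}).
\end{equation}

Suppose that $\iota=0$. Apply Lemma \ref{lm:pert}(a), with $U=0$, in the region
\[
\big\{-\tfrac12(K-1)t_*<t\le t_*,\ \ |x|<(K-1)t_*+t\big\}.
\]
This region contains the origin. So $(T(x_0),x_0)\in D$, which is absurd. Hence $\iota=\pm1$.

Now apply Lemma \ref{lm:pert}(a), with $U=\iota U_\ell$, in $\{\frac12<t\le t_*,\ |x|<Kt\}$. By \eqref{slice}, $\vec u_{\lambda_n}(1)\to\iota\vec U_\ell(1)$ in $H^1\times L^2(B_K)$. The sequence $\lambda_n$ was arbitrary, and \eqref{conv} follows. \qed

\section{Regularity of the blow-up surface near an ODE point}\label{s:reg}

In this section $p\ge2$, and the data belong to $H^2_{\loc}\times H^1_{\loc}$. We shall use that $p\le p_S$ is equivalent to $2a+2\ge d$.

\subsection{Convergence of second derivatives}

\begin{lemma}\label{lm:H2}
If $x_0$ is an ODE point, there is $K_0>1$ such that $\vec u_\lambda(1)\to\iota\vec U_\ell(1)$ in $H^2\times H^1(B_{K_0})$.
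\end{lemma}

\begin{proof}
We may assume that $\iota=1$. Take $K_0>1$ smaller than the constant $K$ in the definition of an ODE point. Let $v=u_\lambda-U_\ell$ and
\[
A(\lambda)=\|\partial\nabla v(1)\|_{L^2(B_{K_0})}.
\]
By persistence of regularity, $A$ is locally bounded for small $\lambda>0$. We work in $\{\frac14<t\le1,\ |x|<K_0t\}$, where $\|v\|_{X^1}=o(1)$ by Lemma \ref{lm:pert}(a). Differentiating the equation gives
\[
|\Box\nabla v|\lesssim|\nabla v|+|v|+|v|^{p-1}+|v|^{p-1}|\nabla v| .
\]
Hence $\|\Box\nabla v\|_{L^1_tL^2_x}\le o(1)(1+\|\nabla v\|_S)$. By \eqref{str}, $\|\nabla v\|_S\lesssim A(\lambda)+o(1)$. The energy inequality in the cone now gives
\[
\|\partial\nabla v(\tfrac12)\|_{L^2(B_{K_0/2})}\le(1+o(1))A(\lambda)+o(1).
\]
By scaling, $A(\lambda/2)$ is $2^{-(a+2-d/2)}$ times the left side, and this factor is at most $\frac12$. It follows that $A(\lambda)\to0$.
\end{proof}

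\subsection{Decay for the linearized equation}
Fix $\ell_*<1$ and $1<K<K'<1/\ell_*$. For $\theta\ge0$, define the shrinking region
\[
\Rg_\theta=\big\{\tfrac\theta2<t\le1,\ \ |x|<\min(K't,\,K-1+t)\big\}.
\]
Let $\mathcal C=\{|x|<K't\}$. Implicit constants may now depend on $\ell_*$, $K$ and $K'$.

\begin{lemma}\label{lm:lin}
Let $|\ell|\le\ell_*$. Let $v$ solve $\Box v=F'(U_\ell)v$ in $\Rg_0$, with $\|\vec v(1)\|_{H^2\times H^1(B_K)}\le1$. For every small $\theta>0$ there are $\sigma\in\R$ and $\mu\in\R^d$, with $|\sigma|+|\mu|\lesssim1$, such that the function
\[
r(t,x)=\theta^a\big(v+\sigma\,\partial_tU_\ell-\mu\cdot\nabla_\ell U_\ell\big)(\theta t,\theta x)
\]
satisfies
\[
\sup_{1/2\le t\le2}\|\vec r(t)\|_{H^2\times H^1(B_{K't})}\lesssim\theta\,|\log\theta|^{1/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to $\ell=0$.} Use Lorentz coordinates $(t',x')$ with $t'=z_\ell$. On $\mathcal C$ we have $t'\approx t$. With $n=a+1$, the equation becomes
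\begin{equation}\label{EPD}
\Box v=n(n+1)\,t'^{-2}v .
\end{equation}
We have $\partial_tU_\ell=\mathrm{const}\cdot t'^{-n}$. Since $Q(z_\ell,z_\ell)=1$, the components of $\nabla_\ell z_\ell$ form a basis of the linear forms in $x'$. Hence $\partial_tU_\ell$ and $\nabla_\ell U_\ell$ form a basis of the solutions $t'^{-n}P(x')$ of \eqref{EPD} with $P$ affine.

Apply the energy inequality to $v$ and $\partial v$. For a small constant $c>0$, it bounds $v$ in $H^2\times H^1$ on the slice $\mathcal C\cap\{t'=c\}$. Extend these data to $\R^d$ and solve \eqref{EPD} for $0<t'\le c$. By finite speed of propagation, the result agrees with $v$ in $\mathcal C$.

In the same way, a bound on a slice $\mathcal C\cap\{t'=C\theta\}$, with $C$ large, gives after rescaling the same bound on the slices $\mathcal C\cap\{t=s\}$ for $\theta/2\le s\le2\theta$.

Dropping the primes and rescaling, we are reduced to the following statement. Let $v$ solve \eqref{EPD} on $(0,1]\times\R^d$, with $\|\vec v(1)\|_{H^2\times H^1}\le1$. Then there is an affine function $P$, with bounded coefficients, such that the rescaled $H^2\times H^1$ norm of $v-t^{-n}P$ on $\{t=\theta,\ |x|\le C\theta\}$ is $O(\theta|\log\theta|^{1/2})$.

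\emph{Step 2: the equation in frequency.} Let $k=\langle\xi\rangle$ and $A(\xi)=k|\hat v(1,\xi)|+|\partial_t\hat v(1,\xi)|$, so that $\|kA\|_{L^2}\lesssim1$. Since $\int_{1/k}^1k^{-1}t^{-2}\,dt\le1$, Gronwall's lemma gives
\begin{equation}\label{hi}
k|\hat v|+|\partial_t\hat v|\lesssim A\qquad\text{for }1/k\le t\le1 .
\end{equation}
For $t\le1/k$, let $f=t^n\hat v$ and $B=Ak^{-n-1}$. At $t=1/k$ we have $|f|+k^{-1}|f'|\lesssim B$. Moreover,
\[
(t^{-2n}f')'=-|\xi|^2t^{-2n}f .
\]
Integrating from $1/k$, and using $2n>1$, we get
\[
|f'(t)|\lesssim tk^2\Big(B+\sup_{[t,1/k]}|f|\Big).
\]
By Gronwall's lemma, $|f|\lesssim B$. Hence $f(0,\xi)$ exists, and
\begin{equation}\label{lo}
|f(t)-f(0)|+t|f'(t)|\lesssim(tk)^2B\qquad\text{for }0<t\le1/k .
\end{equation}

\emph{Step 3: conclusion.} Split $v=v_{\rm hi}+v_{\rm lo}$ according to whether $k>1/\theta$ or $k\le1/\theta$. By \eqref{hi}, the rescaled norm of $v_{\rm hi}$ at $t=\theta$ is $O(\theta^{a+2-d/2})$, and this is $O(\theta)$.

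Let $G$ be the inverse Fourier transform of $\mathbf 1_{\{k\le1/\theta\}}f(0,\xi)$, and let $P$ be the Taylor polynomial of order one of $G$ at the origin. Since $2n\ge d$, the Cauchy--Schwarz inequality gives
\[
\int kB\,d\xi\lesssim1,\qquad\int_{k\le1/\theta}k^2B\,d\xi\lesssim|\log\theta|^{1/2}.
\]
So $P$ has bounded coefficients, and $|\nabla^2G|\lesssim|\log\theta|^{1/2}$. Together with \eqref{lo}, this shows that on $\{t=\theta,\ |x|\le C\theta\}$
\[
\big|\nabla^j\partial_t^i\big(v_{\rm lo}-t^{-n}P\big)\big|\lesssim\theta^{2-n-i-j}|\log\theta|^{1/2}\qquad(i\le1,\ i+j\le2).
\]
Since $\theta^a\theta^{2-n}=\theta$, the lemma follows.
\end{proof}

\subsection{Improvement of the excess}
For a solution $u$ defined on $\{1\}\times B_K$, let
\[
\E(u,\ell)=\|\vec u(1)-\vec U_\ell(1)\|_{H^2\times H^1(B_K)} .
\]

\begin{lemma}\label{lm:imp}
Let $0<\alpha<1$. There are $\theta\in(0,\frac14)$, $\eps_1>0$ and $C_1>0$ with the following property. Assume that $|\ell|\le\ell_*$ and $\E:=\E(u,\ell)\le\eps_1$. Then $u$ is defined on $\Rg_\theta$, and $\|u-U_\ell\|_{X^2}\le C_1\E$ on this region. Moreover, there are $\sigma$ and $\ell'$, with $|\sigma|+|\ell'-\ell|\le C_1\E$, such that $\tilde u(t,x)=\theta^au(\sigma+\theta t,\theta x)$ satisfies
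\[
\E(\tilde u,\ell')\le\theta^\alpha\E .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lm:pert}(b), $u-U_\ell=v^L+O_\theta(\E^2)$ in $X^2$ on $\Rg_\theta$. Let $\sigma$ and $\mu$ be given by Lemma \ref{lm:lin} for $v^L$, so that $|\sigma|+|\mu|\lesssim\E$. Let $\ell'=\ell+\mu$. By Taylor's formula, in $C^2(\Rg_\theta)$,
\[
U_{\ell'}(t-\sigma,x)-U_\ell(t,x)=-\sigma\,\partial_tU_\ell+\mu\cdot\nabla_\ell U_\ell+O_\theta(\E^2).
\]
If $\theta$ is small, and $\eps_1$ is small in terms of $\theta$, the ball $\{\sigma+\theta\}\times B_{K\theta}$ lies in $\Rg_\theta\cap\{t\le2\theta\}$. Hence
\[
\E(\tilde u,\ell')\lesssim\theta|\log\theta|^{1/2}\E+C_\theta\E^2 .
\]
Choose first $\theta$, and then $\eps_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:reg}}
Let $x_0$ be an ODE point with slope $\ell_0$. We may assume that $\iota=1$. Let $K_0$ be given by Lemma \ref{lm:H2}. Choose $\ell_*>|\ell_0|$ and $1<K<K'<\min(K_0,1/\ell_*)$, and fix $\alpha\in(0,1)$. Let $\eps\le\eps_1$ be small.

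By Lemma \ref{lm:H2} and the continuity of translations, there is $\lambda>0$ such that, for all $y$ near $x_0$, the function
\[
u^0(t,x)=\lambda^au\big(T(x_0)-\lambda t,\ y+\lambda x\big)
\]
satisfies $\E(u^0,\ell_0)\le\eps$.

\emph{Step 1: iteration.} Applying Lemma \ref{lm:imp} repeatedly, we obtain times $\tau_j$ and slopes $\ell_j$ such that, with $\lambda_j=\theta^j\lambda$,
\[
u^j(t,x)=\lambda_j^au(\tau_j-\lambda_jt,\ y+\lambda_jx)\qquad\text{satisfies}\qquad\E(u^j,\ell_j)\le\theta^{\alpha j}\eps .
\]
Moreover,
\[
\lambda_j^{-1}|\tau_{j+1}-\tau_j|+|\ell_{j+1}-\ell_j|\le C_1\theta^{\alpha j}\eps .
\]
If $\eps$ is small, then $|\ell_j|\le\ell_*$ at every step, so the iteration does not stop. The sequences converge to limits $\tau(y)$ and $\ell(y)$, and
\[
\lambda_j^{-1}|\tau_j-\tau(y)|+|\ell_j-\ell(y)|\lesssim\theta^{\alpha j}\eps .
\]

Given $0<s\le\frac34\lambda$, choose $j$ such that $\frac34\theta<s/\lambda_j\le\frac34$. In the variables of $u^j$, the ball $\{\tau(y)-s\}\times B(y,Ks)$ lies in $\Rg_\theta$. The bound on $u^j-U_{\ell_j}$ in this region gives
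\begin{equation}\label{rate}
\E\big(s^au(\tau(y)-s\,\cdot\,,\ y+s\,\cdot\,),\ \ell(y)\big)\lesssim(s/\lambda)^\alpha ,
\end{equation}
uniformly for $y$ near $x_0$.

\emph{Step 2: openness.} The solution is defined at $(\tau(y)-s,y)$ for all small $s$, so $T(y)\ge\tau(y)$. Suppose that $T(y)>\tau(y)$. Then $u$ is continuous with values in $H^1$ near $(\tau(y),y)$. Since $a\ge\frac d2-1$, the H\"older and Sobolev inequalities give
\[
s^{a-d/2}\|u(\tau(y)-s)\|_{L^2(B(y,s))}\to0\qquad\text{as }s\to0 .
\]
This contradicts \eqref{rate}. Hence $T(y)=\tau(y)$. By \eqref{rate}, $y$ is an ODE point, with the stated rate of convergence. Thus $\mathcal O$ is open, and by Theorem \ref{th:main} it contains almost every non-characteristic point.

\emph{Step 3: regularity of $T$.} Let $y$ and $y'$ be near $x_0$. Put $s=4|y-y'|$ and $t=T(y)-s$. Since $T$ is $1$-Lipschitz, $s'=T(y')-t$ lies in $[\frac34s,\frac54s]$, and $B(y,s/2)\subset B(y',s')$.

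Apply \eqref{rate} at both points. After rescaling by $s$, the Cauchy data at time $t$ of $U_{T(y),y,\ell(y)}$ and $U_{T(y'),y',\ell(y')}$ differ by $O(s^\alpha)$ on $B(y,s/2)$. For a function $U$ of the form \eqref{ODE},
\[
\frac{aU}{\partial_tU}=t_0-t+\ell\cdot(x-x_0).
\]
After rescaling, $U$ and $\partial_tU$ are bounded above and below on the ball. So the two affine functions given by this formula differ by $O(s^{1+\alpha})$ in quadratic mean on $B(y,s/2)$, and hence uniformly on this ball. It follows that
\[
|\ell(y)-\ell(y')|\lesssim|y-y'|^\alpha,\qquad|T(y')-T(y)-\ell(y)\cdot(y'-y)|\lesssim|y-y'|^{1+\alpha}.
\]
Therefore $T$ is $C^{1,\alpha}$ near $x_0$, with $\nabla T=\ell$ and $|\nabla T|\le\ell_*<1$. \qed

\appendix
\section{Exceptional points}\label{app}

Let $d\in\{3,4\}$ and $p=p_S\in\{5,3\}$, so that $2a+2=d$. By a theorem of Ding \cite{Ding}, the equation
\[
-\Delta_{S^d}q+\frac{d(d-2)}4q=q^p\qquad\text{on }S^d\subset\R^{d+1}
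\]
has a sign-changing solution invariant under $O(2)\times O(d-1)$. This solution is real analytic. So $q(\xi)=f(\xi_1^2+\xi_2^2)$, where $f$ is analytic in a neighborhood of $[0,1]$.

Let $w(y)=f(y_1^2+y_2^2)$. In the chart $y\mapsto(y,\sqrt{1-|y|^2})$ of the upper hemisphere,
\[
\Delta_{S^d}=\Delta-(y\cdot\nabla)^2-(d-1)\,y\cdot\nabla .
\]
Hence
\[
(y\cdot\nabla)^2w+(2a+1)\,y\cdot\nabla w+a(a+1)w-\Delta w=w^p
\]
in the unit ball. By analyticity, the same equation holds for $y_1^2+y_2^2\le K^2$, for some $K>1$. It says exactly that $(1-t)^{-a}w(x/(1-t))$ solves \eqref{NLW} where $|(x_1,x_2)|<K(1-t)$.

Choose data in $C_c^\infty$ that agree with those of this solution on $\{|(x_1,x_2)|<K,\ |x|<5\}$. By finite speed of propagation, the corresponding solution $u$ coincides with it on
\[
\{t\ge0,\ \ |(x_1,x_2)|<K(1-t),\ \ |x|<5-t\}.
\]
Every point of the ball $\{x_1=x_2=0,\ |x|<1\}$ is then non-characteristic, with $T=1$. At such a point, $u_\lambda(1)=w$ on $B_1$ for all small $\lambda$. Since $w$ changes sign in $B_1$, none of these points is an ODE point.

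\end{document}
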